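\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}[theorem]{Theorem}
\newtheorem{lem}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vdim}{vdim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}

\title{Free rational curves and stability on Fano varieties}
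\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tian showed that a separably uniruled variety of Picard number one is separably rationally connected unless its tangent sheaf is unstable. We prove this for Fano varieties without assuming that a free curve exists. In particular, a smooth Fano variety of Picard number one is separably rationally connected if and only if all quotients of its tangent bundle have positive degree. We also construct free curves in the borderline case, where quotients of degree zero occur: every smooth $F$-split Fano variety, and more generally every smooth projective globally $F$-regular variety, is separably uniruled and freely rationally connected.
\end{abstract}

\maketitle

A Fano variety is covered by rational curves in any characteristic. In positive characteristic the covering families may be inseparable, and it is hard to find even one rational curve which deforms freely. Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and varieties have positive dimension.

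\begin{defn}
A non-constant map $u:\PP^1\to X^{\sm}$ is \emph{free} (resp.\ \emph{very free}) if $u^*T_X$ is nef (resp.\ ample). A smooth variety is \emph{separably uniruled} if it has a free curve, and \emph{freely rationally connected} if two general points lie on a free curve \cite{Shen}. A variety $X$ is \emph{separably rationally connected} if some family of maps $\PP^1\to X$ has a dominant and separable two point evaluation map.
\end{defn}

Let $X$ be normal and projective of Picard number one. Tian \cite[Theorem 5]{Tian} proved that if $X^{\sm}$ is separably uniruled and $T_X$ is semistable, then $X$ is separably rationally connected. For smooth $X$ with cyclic Picard group, Starr and Tian \cite{ST} replaced semistability by the absence of differential forms. Both results start from a free curve. Such a curve exists when $p$ is prime to the uniruling index \cite{STZ}, but Waldron and Witaszek \cite{WW} found a smooth Fano fourfold with none. Jovinelly, Lehmann and Riedl obtain very free curves of higher genus from positivity of $T_X$ \cite{JLR1}, and deduce that globally $F$-regular varieties are rationally chain connected \cite{JLR3}. This leaves the following question.

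\begin{ques}
Do the slopes of $T_X$ force the existence of a free rational curve?
\end{ques}

We allow the following singularities.

\begin{defn}
A normal projective variety $X$ is \emph{of Fano type} if there is an effective $\QQ$-divisor $\Delta$ such that $-(K_X+\Delta)$ is ample and, for every effective Cartier divisor $D$, the pair $(X,\Delta+\eps D)$ is klt for small $\eps>0$.
\end{defn}

When log resolutions exist this is the usual notion. It includes smooth Fano varieties. It also includes projective globally $F$-regular varieties \cite[Theorem 4.3, Corollary 6.1]{SS}.

\begin{thm}\label{thm:main}
Let $X$ be a $\QQ$-factorial variety of Fano type and Picard number one.
\begin{enumerate}
\item If $X$ is not separably rationally connected, then $\mu_{\min}(T_X)\le 0$, and so $T_X$ is unstable. If $X$ is smooth, it is separably rationally connected if and only if $\mu_{\min}(T_X)>0$.
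\item If $X$ is smooth and $F$-split, then it has a free curve whose splitting type is a positive multiple of the sequence of Harder--Narasimhan slopes of $T_X$.
\end{enumerate}
\end{thm}

Both parts come from statements which hold for any Picard number.

\begin{thm}\label{thm:ample}
Let $Y$ be a $\QQ$-factorial variety of Fano type. Suppose that there is a map $f:C\to Y^{\sm}$ from a smooth projective curve such that $f^*T_Y$ is ample. Then $Y$ is separably rationally connected. If moreover $Y$ is the image of a smooth variety under a finite purely inseparable morphism, then $Y^{\sm}$ contains a very free rational curve.
\end{thm}

\begin{thm}\label{thm:split}
Every smooth projective globally $F$-regular variety is separably uniruled and freely rationally connected.
\end{thm}

Theorem \ref{thm:split} applies to all smooth $F$-split Fano varieties, since they are globally $F$-regular \cite{Smith}. Here $T_X$ need not be ample on any curve, so we must make its degree zero part exactly trivial on a rational curve. This is done by the next lemma. A free curve $u$ on a smooth variety $U$ defines a degree $c_1(E)\cdot u$ for torsion-free sheaves, hence a notion of $u$-semistability. General deformations of $u$ cover $U$ and avoid any given subset of codimension two \cite[II.3.7]{Kollar}. So Harder--Narasimhan filtrations exist, and we may discard such subsets at will. We call a bundle on $\PP^1$ \emph{balanced} if it has the form $\OO(a)^{\oplus r}$.

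\begin{lem}\label{lem:restriction}
Let $u$ be a free curve on a smooth variety $U$, and let $E_1,\dots,E_m$ be $u$-semistable. Then there is a free curve, whose class as a function on $\operatorname{Pic}U$ is a positive multiple of that of $u$, on which all the $E_i$ are balanced.
\end{lem}

An approximate statement of this kind in characteristic zero is due to Lehmann and Riedl \cite{LR}. We also use three results of Jovinelly, Lehmann and Riedl.
\begin{enumerate}
\item[(A)] If $X$ is normal and projective, and every nonzero torsion-free quotient of $T_X$ has pseudo-effective and numerically nontrivial first Chern class, then $T_X$ is ample on some complete curve in $X^{\sm}$ \cite[Theorem 1.7]{JLR1}.
\item[(B)] If $X$ is projective and globally $F$-regular, there is a finite purely inseparable cover $Y\to X$ such that $Y$ is globally $F$-regular and $T_Y$ is ample on some complete curve in $Y^{\sm}$ \cite[Theorems 1.2, 1.3]{JLR3}.
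\item[(C)] If $X$ is normal, projective and $F$-split, every quotient of $T_X$ has pseudo-effective first Chern class, and sheaves semistable for a nef curve class are strongly semistable \cite[Theorem 1.8, Corollary 3.4]{JLR3}.
\end{enumerate}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:split}, assuming Theorem \ref{thm:ample} and Lemma \ref{lem:restriction}]
In Theorem \ref{thm:main}(1), if $\mu_{\min}(T_X)>0$ we apply (A) and Theorem \ref{thm:ample}. Since $-K_X$ is ample, $\mu_{\min}(T_X)\le0$ implies instability. Conversely, every nonzero torsion-free quotient of $T_X$ has positive degree on a general very free curve.

Now let $X$ be smooth and globally $F$-regular, and take $\pi:Y\to X$ as in (B). A power of the Frobenius of $X$ factors through $\pi$. So $Y$ is $\QQ$-factorial, and Theorem \ref{thm:ample} gives a very free curve $u$ in $Y^{\sm}$. By (C), the Harder--Narasimhan factors of $T_X$ for the class $\pi_*u$ are strongly semistable with slopes $\ge0$. Hence their pull-backs to $Y^{\sm}$ are $u$-semistable. Apply Lemma \ref{lem:restriction} to these sheaves and to the Harder--Narasimhan factors of $T_Y$, whose slopes are positive. The resulting curve $u'$ is very free in $Y^{\sm}$. The pull-back of $T_X$ to it is an iterated extension of balanced bundles with decreasing nonnegative slopes, so it is their direct sum. Thus $\pi\circ u'$ is free with the asserted splitting type, and its deformations join two general points.
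\end{proof}

We turn to Theorem \ref{thm:ample}. Its conclusions are insensitive to enlarging $k$. Let $n=\dim Y$ and let $g$ be the genus of $C$. Ample bundles on curves are $p$-ample \cite{Har}. So after composing with Frobenius we may assume that $H^1(f^*T_Y(-D))=0$ for all effective $D$ of degree two. Then $f^*T_Y(-c)$ is globally generated for $c\in C$, and therefore
\begin{equation}\label{eq:flag}
f^*T_Y\text{ is an iterated extension of line bundles of degrees }\mu_1,\dots,\mu_n\ge1 .
\end{equation}
The same holds for small deformations of $f$. Those fixing one point move a second point in a dense set. By rigidity, every rational map from $Y$ to an abelian variety is constant. So the class group of $Y$ is finitely generated, by the N\'eron--Severi theorem.

Choose $\ell$ so that $H=-\ell(K_Y+\Delta)$ is very ample. General sections $y=(y_0,\dots,y_n)$ and $z$ of $H$ map $Y$ finitely and birationally onto a hypersurface $Y_1=\{F(y,z)=0\}$, with $F$ monic in $z$ and $F_z=\partial F/\partial z\neq0$. Choose a form $G(y,z)$, divisible by $y_0F_z$ and nonzero on $Y$, whose zero set $B=\bigcup B_i\subset Y$ contains $\Delta$ and whose components generate the class group. Then $Y^\circ=Y\setminus B$ is smooth, affine and factorial, with \'etale coordinates $x_j=y_j/y_0$. Let $R=\sum\rho_iB_i$ be the ramification divisor of $y:Y\to\PP^n$.

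We describe curves near the zeros of $G$ by the finite dimensional models of Drinfeld \cite{Dri}.

\begin{defn}
A \emph{multiarc} of order $r$ on a flat family of curves $\Gamma$ consists of a relative effective Cartier divisor $w$, finite of degree $r$, and functions $(y,z)$ on the completion of $\Gamma$ along $w$, such that $F(y,z)=0$ and $\dv G(y,z)=w$. We also write $w$ for a local equation, and call its points the \emph{roots}.
\end{defn}

Let $a\ge3$. As $F_z$ divides $w$, the substitution $z'=z+(w^a/F_z)\zeta$ and Hensel's lemma correct any solution of $F\equiv0\bmod w^a$ to an exact one. This is the only solution congruent to $z$ modulo $w^2$. Thus
\begin{equation}\label{eq:hensel}
\parbox{0.85\textwidth}{if $(w,y,z)$ is a multiarc and $y'\equiv y \bmod w^a$, there is a unique multiarc $(w,y',z')$ with $z'\equiv z\bmod w^{a-1}$.}
\end{equation}
We say that these two multiarcs \emph{agree to level $a$}. The classes are the triples $(w,\ y\bmod w^a,\ z\bmod w^a/F_z)$ with $F\equiv 0\bmod w^a$ and $\dv G=w$. They form a scheme $\DD^a_r(\Gamma)$ of finite type, and $\DD_r^{a+1}\to\DD_r^a$ is an affine bundle of rank $(n+1)r$. Taking the union of two disjoint multiarcs is an \'etale operation. For $Z\subset\DD^3_r$ put $\vdim Z=\dim Z-3(n+1)r$.

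For a map $u:\PP^1\to Y$ meeting $Y^\circ$, let $T_u=\mathcal{H}om(u^*\Omega_Y,\OO)$, and let $w_u$ be the part of $u^*\dv G$ supported on $u^{-1}(Y^{\sing})$. Most of the work goes into the following statement.

\begin{lem}\label{lem:key}
There is such a map $u$ for which every summand of $T_u$ has degree greater than $3\deg w_u$.
\end{lem}

The theorem follows by globalizing a local deformation. A related local-to-global argument appears in \cite{XX}.

\begin{proof}[Proof of Theorem \ref{thm:ample}, assuming Lemma \ref{lem:key}]
We may assume that $\Sigma=u^{-1}(Y^{\sing})$ is not empty. Fix two points $t_1,t_2$ mapping to $Y^\circ$, and let $A=\widehat{\OO}_{Y\times Y,(u(t_1),u(t_2))}[[\eps]]$. Take any deformation over $k[[\eps]]$ of the formal germs of $u$ at $\Sigma$. It gives a multiarc over $A$ whose divisor $w$ deforms $w_u$.

We deform $u$ over $A$ order by order, as a map to $Y^{\sm}$ away from $\Sigma$ and to $Y_1$ near $\Sigma$. We require it to agree to level $3$ with the given multiarc, and to take the tautological values at $t_1,t_2$. At each step lifts exist on $\PP^1\setminus\Sigma$ by smoothness, and near $\Sigma$ by \eqref{eq:hensel}. The obstruction to gluing them lies in $H^1(T_u(-3w_u-t_1-t_2))=0$. We get a map $\PP^1_A\to Y_1$, which lifts to $Y$ by normality. Since $\operatorname{Frac}A$ is separable over $k(Y\times Y)$, the variety $Y$ is separably rationally connected.

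Now let $X'\to Y$ be finite and purely inseparable with $X'$ smooth. Composing $u$ with Frobenius preserves the inequality of Lemma \ref{lem:key}, so we may assume that $u$ lifts to $X'$. In \'etale coordinates on $X'$, deform each germ by adding $\eps$ times a general vector. The generic deformed germ misses the preimage of $Y^{\sing}$, which has codimension at least two. As $F_z$ lies in the conductor of $Y\to Y_1$, multiarcs which agree to level $3$ send their roots to the same points of $Y$. So the generic member of our family lies in $Y^{\sm}$. Its two point evaluation has surjective differential, so it is very free.
\end{proof}

To prove Lemma \ref{lem:key} we smooth combs whose handles and teeth need not be free. We first find handles with general jets, then teeth which can be attached to a general jet. Finally we show that the slopes of $T_u$ are governed by those of $f^*T_Y$ once there are many teeth.

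Write $J_l$ for the scheme of $l$-jets of arcs. The next proof uses the harmonic sum of Green and Griffiths \cite{GG}. Jets over a curve are also used to construct rational curves in \cite{Jets}.

\begin{lem}\label{lem:jets}
For every $l$ there is an irreducible family $M$ of maps $\PP^1\to Y$ such that the map $M\times\Aff^1\dashrightarrow J_lY^\circ$, taking $(u,t)$ to the jet of $u$ at $t$, is dominant.
\end{lem}

\begin{proof}
Deform $f$ so that it meets $Y^\circ$. Take $m\gg0$. Let $\mathcal R=\bigoplus\mathcal R_w$ be the graded $\OO_C$-algebra of functions on $f^*J_mY^{\sm}$. Locally it is a polynomial algebra in variables $x_{ij}$ of weight $i$, where $1\le i\le m$ and $1\le j\le n$. Use local coordinates adapted to \eqref{eq:flag}. Changes of such coordinates are triangular for a lexicographic order in which larger $i$ dominate. So $\mathcal R_w$ is filtered by line bundles indexed by the monomials, and $\prod x_{ij}^{a_{ij}}$ has degree $-\sum a_{ij}\mu_j$.

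Let $Z$ be an integral cone of dimension $d\ge1$ in the generic fibre. Let $\overline Z\subset\operatorname{Proj}\mathcal R$ be the closure of its projectivization, and $\mathcal R(Z)$ the corresponding quotient of $\mathcal R$. With $\zeta$ the tautological class and $\phi$ the class of a fibre, put
\[
h(Z)=-\frac{\zeta^d\cdot\overline Z}{\zeta^{d-1}\phi\cdot\overline Z}
=-\lim_w\frac{d\,\deg\mathcal R(Z)_w}{w\,\rk\mathcal R(Z)_w},
\]
the limit being over sufficiently divisible $w$. The whole fibre has $h=h_m:=\sum_{i,j}\mu_j/i$. The degree of $\mathcal R(Z)_w$ is at least the sum of the degrees of its standard monomials. These monomials form finitely many translates of coordinate semigroups. On one of dimension $d$, the average exponent of each of its variables $x_{ij}$ is asymptotic to $w/(di)$. Hence
\begin{equation}\label{eq:upper}
h(Z)\le\sum_{x_{ij}\in S}\mu_j/i
\end{equation}
for some set $S$ of variables which are algebraically independent on $Z$.

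Let $e=\lfloor m/c_1\rfloor$, where $c_1$ is a large constant depending only on $(Y,H)$. For $\sigma$ in a basis of $H^0(H)$, consider along the generic jet of $Z$ the linear map
\[
(\alpha,\beta)\mapsto \alpha y_0+\beta\sigma \bmod\tau^{m+1}
\]
on pairs of polynomials of degree $<e$. Suppose that it is injective, and let $\nu_1<\dots<\nu_{2e}$ be the vanishing orders in its image. The corresponding minor has weight $w=\sum\nu_i-e(e-1)\ge e^2$. A change of trivialization of $H$ multiplies it by the $2e$-th power of the transition function at $\tau=0$. So it defines a nonzero map $f^*H^{-2e}\to\mathcal R(Z)_w$. Intersect its divisor with $\zeta^{d-1}$. As $\zeta$ is relatively ample, some component $Z'$ of its zero set satisfies
\[
h(Z')\ge h(Z)-2(H\cdot C)/e,
\]
where $h(Z')$ means $0$ if $d=1$.

Starting from the whole fibre, we can cut in this way at most $nm$ times, so the total loss is bounded independently of $m$. Since $h_m\to\infty$, we reach a cone $Z$ with $h(Z)\ge h_m-O(1)$ on which none of these maps is injective. Then each $\sigma/y_0$ agrees to order $m-e$ with a rational function of degree $<e$. For $c_1$ large these functions satisfy the equations of $Y$ exactly. So the generic jet of $Z$ agrees to order $m-e$ with the generic member of an irreducible family $M$ of maps $\PP^1\to Y$.

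Suppose that the $l$-jets of $M$ are not dense. For a monic polynomial $w$ of degree $v\le m-e$, consider the map $M\dashrightarrow\Aff^{nv}$, $u\mapsto x(u)\bmod w$. If $w$ is a product of $\lfloor v/(l+1)\rfloor$ general factors $(\tau-t)^{l+1}$ and a power of $\tau$, the image has codimension at least $\lfloor v/(l+1)\rfloor$. By semicontinuity of fibre dimension, the same is true for $w=\tau^v$. So $S$ omits at least $\lfloor v/(l+1)\rfloor-n$ variables of weight $<v$. Now \eqref{eq:upper} gives $h(Z)\le h_m-(\log m)/(l+1)+O(1)$, a contradiction.
\end{proof}

Next we construct the teeth. Over a field, a root of a multiarc on a smooth curve determines an arc on $Y$. The root has \emph{type $i$} if $y\ne0$ there and the arc meets $B_i$ transversally at a smooth point of both $Y$ and $B$. It has \emph{type $0$} if $(y,z)$ is a uniformizer times an arc along which $G$ is a unit. Multiarcs with a single root of a given type form an irreducible set; let $d_i$ be its virtual dimension. Then $d_0=-n$. Also $d_i\ge-\rho_i$ for $i\neq 0$: the position of the root is one parameter, meeting $B_i$ is one condition, and the Jacobian of $y$ vanishes to order $\rho_i$.

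Let $\tau$ be the coordinate on $\Aff^1$. For $r=b\deg G$, let $\Pi_b\subset\DD^3_r(\Aff^1)$ be the set of multiarcs $\tau^b\gamma(\tau)$, where $\gamma$ is an arc on the punctured cone over $Y^\circ$. It is a jet scheme of that cone.

\begin{lem}\label{lem:teeth}
There are integers $\delta,\kappa_i$ and an irreducible $\Lambda\subset\DD^3_\delta(\Aff^1)$ such that the following holds for infinitely many powers $q$ of $p$. Let $L_q$ be the closure of the set of disjoint unions of a member of $\Lambda$ and $q(B_i\cdot C)-\kappa_i$ roots of type $i$, for each $i\ne0$. Then $L_q$ contains $\Pi_b$ for some $b$.
\end{lem}

The idea is to attach $C$ to a general arc, smooth the union, and contract $C$ to a cusp. The special fibre of the space of multiarcs is a divisor, and this forces almost all of the degree to survive on the cuspidal curve. For a different way of breaking off almost all of the degree, in characteristic zero, see \cite{JLR2}.

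\begin{proof}
Let $f_q$ be a general deformation of the composite of $f$ with the Frobenius of degree $q\gg0$. We again call its source $C$; the genus is still $g$. It meets $B$ transversally at smooth points of $B$. Fix $c\in C$.

Let $S=\Spec_C\bigoplus_{i\ge0}\OO(ic)$, with zero section $C$ and fibre $S_c=\Aff^1_\tau$. Let $\Gamma=\Spec\bigoplus H^0(C,\OO(ic))$ be the contraction of $C$ to a point $o$. The function $s=1\in H^0(\OO(c))$ has divisor $C+S_c$ on $S$. It makes $\Gamma$ a flat family of curves, smooth for $s\neq0$. The fibre $\Gamma_0$ has a cusp of $\delta$-invariant $g$ at $o$, and its normalization is $S_c$.

Let $\gamma$ be an arc on the cone centred over $f_q(c)$. The map $f_q\cup\gamma$ extends to a map $\Phi$ to $Y^{\sm}$ from the completion of $S$ along $C$, since the obstructions lie in $H^1(f_q^*T_Y((i-1)c))=0$ for $i\ge1$. Put $e=2g+1$ and $b=\deg f_q^*H+e$. The line bundle $\Phi^*H^{-1}(-bC)$ has degree $e$ on $C$. By the same kind of vanishing it has a section $\alpha$ with $e$ general simple zeros on $C$, and with $\alpha\cdot\Phi^*(y,z)=\tau^b\gamma$ on $S_c$. The functions $\alpha\cdot\Phi^*(y,z)\in\widehat\OO_{\Gamma,o}$ form a multiarc over $k[[s]]$. Its generic member has $e$ roots of type $0$ and $\deg f_q^*B_i$ roots of type $i$.

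Consider the closure in $\DD^3_r(\Gamma)$ of the set of multiarcs over $s\ne0$ with these types of roots. Since $f_q(c)$ is general, one of its components contains every $\tau^b\gamma$. Let $Z$ be a component of the divisor $s=0$ in it which still contains them all. Then
\[
\vdim Z=\sum_{i\ne 0} d_i\deg f_q^*B_i-ne .
\]
Split the geometric generic point of $Z$ into its part $\zeta'$ at $o$, of order $r'$, and the rest $\zeta''$. The splitting extends \'etale locally. So $\zeta'$ is a limit of $e'\le e$ roots of type $0$ and $\kappa_i\ge0$ roots of type $i$, and $\zeta''$ is a limit of the remaining roots. Using a relative \'etale coordinate which extends $\tau$, we see that $\zeta''$ is such a limit on $\Aff^1$ as well.

Pull back to the normalization $\Aff^1$ of $\Gamma_0$. This map of level $3$ schemes has fibres of dimension at most $(n+2)g$: at most $g$ for the divisor and $g$ for each $y_j$. So the closure $Z'\subset\DD^3_{r'}(\Aff^1)$ of $\zeta'$ satisfies
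\begin{equation}\label{eq:lower}
\vdim Z'\ge-\sum\rho_i\kappa_i-ne'-(n+2)g .
\end{equation}

We claim that $r'$ is bounded independently of $q$. Assume $r'>0$. Let $\mathbb K$ be the function field of the preimage of $Z'$ at level $4$. Represent its generic point by an arc $(y,z)$ over $\mathbb K$ with $y$ polynomial of degree $<4r'$, and put $b'=\min\ord y_j$. This arc is algebraic and dominates $Y$. So $\ord_\tau$ restricts to a valuation $v$ of $k(Y)$ which is trivial or a multiple of a divisorial one. Let $a(v)$ be its log discrepancy on $Y$, taken to be $0$ if $v$ is trivial.

A derivation $\partial$ of $\mathbb K/k$ acts on coefficients, and $\ord\partial\psi\ge\ord\psi$ for every series $\psi$. Write $dx_1\wedge\dots\wedge dx_n$, whose divisor is $R-(n+1)\dv y_0$, in logarithmic coordinates for $v$. We find that for any $n+1$ derivations
\[
\ord\det(\partial_iy_j)\ge a(v)+v(R)+(n+1)b'.
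\]
So the $\partial y$ span a submodule of $\mathbb K[[\tau]]^{n+1}$ of at least this colength, and it contains $\tau^{3r'}\mathbb K[[\tau]]^{n+1}$. The map $\partial\mapsto\partial y$ is injective, as $\partial y=0$ implies $\partial z=0$. Hence
\begin{equation}\label{eq:upper2}
\vdim Z'\le-a(v)-v(R)-(n+1)b' .
\end{equation}

A section of a power of $H$ with divisor supported on $B$ is a ratio of forms which divide a power of $G$. So its number of zeros is constant in a family of multiarcs. Apply this to the effective divisor $R+\Delta\sim_\QQ(n+1-1/\ell)H$. It gives
\[
\sum\rho_i\kappa_i\le v(R+\Delta)+(n+1-1/\ell)(b'-e').
\]
Together with \eqref{eq:lower} and \eqref{eq:upper2}, this yields
\[
a(v)-v(\Delta)+b'/\ell\le(n+2)g .
\]
Since $Y$ is of Fano type, $a(v)-v(\Delta)\ge\eps\,v(\dv G)$ for a fixed $\eps>0$. Thus $r'=v(\dv G)+b'\deg G$ is bounded, and so are the $\kappa_i$.

Take an irreducible component of $\DD^3_{r'}(\Aff^1)$ containing $Z'$, and add $e-e'$ roots of type $0$ to obtain $\Lambda$. Then $L_q$ contains the image of $Z$, hence $\Pi_b$. There are only finitely many possibilities for $(\Lambda,\kappa_i)$, so one of them occurs for infinitely many $q$.
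\end{proof}

Fix a large $q$ as in the lemma. In the normalized blow-up of $L_q$ along the closure of $\Pi_b$, choose a smooth open set $T$ on which the exceptional locus is a prime divisor $T_0=\{\eps=0\}$, flat over $\Pi_b$. Let $T^a$, $T_0^a$, $\Pi^a_b$ be the pull-backs to level $a$. Then $T_0^a$ dominates $J_{ar-b-1}Y^\circ$. From now on $s$ denotes the number of irreducible components of the geometric generic fibre of this map. It does not depend on $a$.

\begin{lem}\label{lem:combs}
For each $a\ge3$ there are irreducible families $M_N$ of polynomial solutions $(y,z)$ of $F=0$, for $N=N_0,N_0+s,\dots$, with the following properties. Write $u_N:\PP^1\to Y$ for the map given by the generic member.
\begin{enumerate}
\item The $ar$-jets of $M_N$ are dense, and $u_N(\infty)\in Y^\circ$.
\item The multiarc of the generic member along $G=0$ is the disjoint union of a part of fixed order and $N-N_0$ \emph{teeth}. Up to a translation and a unit, each tooth agrees to level $a$ with the generic member of $L_q$.
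\item Over some discrete valuation ring, the generic member of $M_{N+s}$ specializes to $\prod_{j=1}^s(\tau-t_j)^b$ times that of $M_N$, with each $t_j$ transcendental over $k(M_N)$. The new tooth at $t_j$ comes from a point of $T^a$ with $\eps\ne0$. Its specialization is generic in the $j$-th geometric component of the fibre of $T_0^a$ over the jet of $u_N$ at $t_j$.
\end{enumerate}
\end{lem}

In (3), the components are numbered once over an algebraic closure of $k(M_N)(t)$. We call $(M_N)$ a \emph{sequence of combs of level $a$}. The proof is a dimension count in the spirit of \cite[II.7.9]{Kollar}.

\begin{proof}
Let $d$ be the $H$-degree of the curves given by Lemma \ref{lem:jets} for $l=ar$. Let $\cS_N$ be the scheme of the following data:
\begin{itemize}
\item polynomials $(y,z)$ of degree $\le d+Nb$ with $F(y,z)=0$;
\item a factorization of $G(y,z)$, up to a nonzero constant, into coprime monic polynomials $w_0,w_1,\dots,w_N$ of degrees $d\deg G,r,\dots,r$;
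\item for $j\ge1$, a scalar $t_j$, a unit $\omega_j$ modulo $w_j^a$, and a point of $T^a$ over the multiarc $(w_j,\omega_jy,\omega_jz)$ written in the coordinate $\tau-t_j$.
\end{itemize}
An infinitesimal deformation of $y$ and of the multiarcs along the $w_j$ determines one of $z$. Indeed, use \eqref{eq:hensel} at the roots and \'etaleness elsewhere. So $\cS_N$ is formally cut out by the conditions matching $y$ with the multiarcs, which are $(n+1)ar$ equations for each $j\ge1$ and a fixed number for $j=0$. Hence all its components have dimension at least $N\Theta-c_0$, where $c_0$ is a constant and
\[
\Theta=(n+1)b+1+ar+\dim T^a-(n+1)ar=2+ar+\dim T_0-\dim\Pi_b .
\]
Let $\eps_j$ be the function $\eps$ of the $j$-th tooth. Division by $(\tau-t_j)^b$ maps $\{\eps_j=0\}\subset\cS_{N+1}$ to $\cS_N$. This locus is obtained by choosing $t_j$ and $\omega_j$ and pulling back $T_0^a\to\Pi_b^a$. So this forgetful map is flat of relative dimension $\Theta-1$.

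Consider the components $M$ of all the $\cS_N$ which have dense $ar$-jets. They exist by Lemma \ref{lem:jets}. Choose one for which the excess $\dim M-N\Theta$ is minimal. The $s$ geometric components in (3) determine $s$ kinds of degenerate tooth, that is, components of $\{\eps_{N+1}=0\}$ over $M$. Attach $h\gg0$ generic degenerate teeth of each kind. We get a component $M^0$ of the locus in $\cS_{N+hs}$ where all the new $\eps_j$ vanish, and $\dim M^0=\dim M+hs(\Theta-1)$.

Let $M'\supset M^0$ be a component of $\cS_{N+hs}$, and let $I$ be the set of new teeth with $\eps_j\ne0$ on $M'$. Then $\dim M'\le\dim M^0+|I|$. By the lower bound for $\dim M'$, the number $hs-|I|$ is bounded independently of $h$. So $I$ contains teeth of every kind. Forget the new teeth outside $I$. By flatness, $M'$ dominates a component of $\cS_{N+|I|}$, and this component has dense $ar$-jets. Minimality of the excess now gives $\dim M'\ge\dim M^0+|I|$.

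Thus the $\eps_j$, $j\in I$, are a system of parameters of $M'$ along $M^0$. Keep one tooth of each kind in $I$, set the other $\eps_j$ equal to zero, and forget those teeth. We obtain a component of $\cS_{N+s}$ of dimension $\dim M+s\Theta$ which satisfies (3). It again has dense jets and minimal excess, so we can repeat. Each new tooth is generic in $T^a$, because it is a proper generization of the generic point of $T^a_0$. It stays generic at later steps, which gives (2).
\end{proof}

The effect of a tooth on a bundle depends on the jet of the handle. So we must allow subsheaves which depend on jets. Let $K_0=\bigcup_l k(J_lY^\circ)$, and let $K$ be its perfect closure. A subspace $V\subset K_0^m$ has coprime Pl\"ucker coordinates $P_\nu$ in the factorial ring $\OO(J_lY^\circ)$. Evaluating them on the jets of an arc gives a pole order $-\min\ord P_\nu$. Let $\pi_i(V)$ be the pole order for the generic arc of type $i$. Let $\pi_\Lambda(V)$ be the sum of the pole orders at the roots of the generic multiarc over $\Lambda$. Put
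\begin{equation}\label{eq:heights}
\hgt_C(V)=\sum_i(B_i\cdot C)\pi_i(V),\qquad
\hgt_q(V)=q\hgt_C(V)-\sum_i\kappa_i\pi_i(V)+\pi_\Lambda(V).
\end{equation}
These are multiplied by $p$ under Frobenius, so they extend to subspaces of $K^m$.

We need some linear algebra. A \emph{degree function} on a vector space $V$ is a real function $d$ on subspaces such that $d(0)=0$ and
\[
d(W+W')+d(W\cap W')\ge d(W)+d(W'),
\]
and which takes finitely many values above any bound. A \emph{filtration} $\lambda$ is a flag $W_1\subset\dots\subset W_t=V$ with weights $\lambda_1>\dots>\lambda_t$. It gives the degree function $\lambda(W)=\sum\lambda_i\dim\gr_iW$. Put
\[
|\lambda|^2=\sum\lambda_i^2\dim\gr_iV,\qquad
\langle d,\lambda\rangle=\sum_{i<t}(\lambda_i-\lambda_{i+1})d(W_i)+\lambda_td(V).
\]
A degree function $d$ has a unique Harder--Narasimhan filtration $\lambda$, weighted by its slopes. It satisfies $d\le\lambda$ and $\langle d,\lambda\rangle=|\lambda|^2$.

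Let $\varphi$ be a family of filtrations of $V$ parameterized by a variety over the ground field of $V$. For a subspace $W$ over a large algebraically closed field, average the generic value of $\varphi(W)$ over the geometric components of the parameter space. This is a degree function. We call its Harder--Narasimhan filtration $\xi$ the \emph{mean} of $\varphi$. By uniqueness, $\xi$ is defined over the perfect closure of the ground field.

Finally, a sublattice $\bigoplus\tau^{c_i}\OO e_i\subset\bigoplus\OO e_i$ on a smooth curve determines a filtration $\varphi$ of the fibre at $\tau=0$, in which $e_i$ has weight $-c_i$. Passing to the sublattice changes the degree of a subbundle $W$ by at most $\varphi(W|_0)$, as one sees from its Pl\"ucker vector. For the whole bundle there is equality.

\begin{lem}\label{lem:lattice}
Let $V\subset K_0^m$. Then $\hgt_q(V)\ge0$, and for $a\gg0$ there is a filtration $\varphi$ of $V\otimes k(T_0^a)$, independent of $a$, with the following property. Let $O$ be a complete discrete valuation ring dominating the local ring of $T^a$ along $T_0^a$, with residue field $\kappa$. Evaluate $V$ on any multiarc over $O$ representing the resulting point. Then the closed fibre of $V\cap O[[\tau]]^m$ is a sublattice of $V\cap\kappa[[\tau]]^m$, with colength $\hgt_q(V)$ and filtration $\varphi$.
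\end{lem}

\begin{proof}
First take the universal multiarc, in which all higher coefficients of $y$ are independent variables. It is defined over a complete discrete valuation ring $A$ with uniformizer $\eps$. As $w\equiv\tau^r\bmod\eps$, we have $P_\nu\in A[[\tau]][1/w]$.

No height one prime $\mathfrak p\not\ni w$ contains all the $P_\nu$. Otherwise $\mathfrak p$ would map to a point of codimension $\ge2$ in $J_lY^\circ$. Differentiating with respect to the free coefficients gives all tangent directions of $J_lY^\circ$ at this point. But the differentials of any two elements of $\mathfrak p$ are proportional modulo $\mathfrak p$, a contradiction.

So after multiplying and dividing by factors of powers of $w$, we get coordinates $P'_\nu\in A[[\tau]]$ which generate an ideal $I$ of finite colength. The total pole order at the roots of $w$ is $\hgt_q(V)$. Hence $P'\equiv\tau^{\hgt_q(V)}P(\gamma)\bmod\eps$, up to a unit. The module $V\cap A[[\tau]]^m$ is reflexive, so it has a basis $(e_i)$, and $\bigwedge e_i$ is a unit times $P'$. This gives the colength and defines $\varphi$.

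Now compare the given multiarc with the universal one, over a discrete valuation ring dominating both $O$ and $A$. By \eqref{eq:hensel}, its coordinates $P''$, normalized by the same factor, are congruent to $P'$ modulo $w^{a-\mathrm{const}}$. So for any given $j$ they are congruent modulo $I^{j+1}$ once $a\gg0$. If $I$ is the unit ideal, there is nothing more to prove. Otherwise blow up $I$, and let $\mathcal I$ be the exceptional ideal. Then $P'$ and $P''$ define subbundles $\mathcal V',\mathcal V''\subset\OO^m$ which agree modulo $\mathcal I^j$. The bundle $\mathcal V''\otimes\mathcal I$ is globally generated, the fibres of the blow-up have dimension $\le1$, and $H^1(\mathcal I^{j-1})=0$ for large $j$ depending only on $I$. Hence $H^1(\mathcal V''\otimes\mathcal I^j)=0$. So each $e_i$ is congruent modulo $I^j$ to a section $e_i''$ of $\mathcal V''$. Their exterior product is a unit times $P''$, so they form a basis. The two closed fibres therefore agree modulo a high power of $\tau$, and have the same colength and filtration.
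\end{proof}

Take a sequence of combs of level $a\gg0$. Evaluating $V$ on the jets of $u_N$ gives a subbundle $V_N\subset\OO^m$ on $\PP^1$, over an algebraic closure of $k(M_N)$. Its degree is minus the sum of the pole orders of $P$. Each tooth contributes $\hgt_q(V)$ to this sum. The part of fixed order contributes at most a constant, and the other points contribute at most $0$. So $-\deg V_N\le N\hgt_q(V)+O(1)$.

On the other hand, in Lemma \ref{lem:combs}(3) the bundle $V_{N+s}$ specializes to a subsheaf of $V_N$. By Lemma \ref{lem:lattice}, its colength at each $t_j$ is $\hgt_q(V)$. It follows that
\begin{equation}\label{eq:degree}
\deg V_N=-N\hgt_q(V)+O(1),
\end{equation}
and that for $N\gg0$ the limit differs from $V_N$ only at the $t_j$.

\begin{lem}\label{lem:slopes}
Let $V\subset K_0^m$, and let $\eta$ be a finite sum of degree functions of filtrations of $V$. Let $\mu$ be the supremum of $(\eta-\hgt_q)(W)/\dim W$ over the nonzero subspaces $W\subset V\otimes K$, and let $\epsilon>0$. For every sequence of combs of sufficiently large level, and all $N\gg0$, every subbundle $W\subset V_N$ satisfies
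\[
d_N(W):=\deg W+N\eta(W)\le(\mu+\epsilon)N\rk W .
\]
Here $\eta$ is evaluated at the generic point of $\PP^1$.
\end{lem}

\begin{proof}
We use induction on $\dim V$; dimension one is \eqref{eq:degree}. The statement for a Frobenius pull-back of $(V,\eta)$, with the weights and $\epsilon$ multiplied by $p$, implies the statement for $(V,\eta)$. So any finitely many subspaces of $V\otimes K$ may be assumed to be defined over $K_0$.

Suppose first that proper subspaces have slopes arbitrarily close to $\mu$. Take one, $V'$, of slope $>\mu-\epsilon'$. The suprema for $V'$ and $V/V'$ are at most $\mu+\epsilon'\dim V$. Exterior multiplication embeds $(V/V')\otimes\det V'$ in an exterior power of $K_0^m$, and on each curve this is an embedding of bundles. By \eqref{eq:degree}, the twist changes $\deg/N$ and $-\hgt_q$ by asymptotically the same amount. So the induction hypothesis applies to both $V'$ and $V/V'$, and gives the result for $V$.

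Otherwise $\mu$ is the slope of $V$, and we shift the weights to make $\mu=0$. Let $\xi$ be the mean of the filtration $\varphi$ of Lemma \ref{lem:lattice}, regarded as a family over $K_0$. Then $\xi(V)=-\hgt_q(V)$. For $0\le\theta\le1$, let $\sigma(\theta)$ be the supremum of the slopes of the proper nonzero subspaces of $V\otimes K$ for the function $\eta+\theta\xi-(1-\theta)\hgt_q$. It is finite, convex and lower semicontinuous, hence continuous, and $\sigma(0)<0$. If $\sigma(1)\le0$, put $\theta=1$. If not, choose $\theta\in(0,1)$ with $\sigma(\theta)=0$. For any $\epsilon'>0$, any large level and $N\gg0$, all subbundles $W$ satisfy
\begin{equation}\label{eq:mixed}
(1-\theta)d_N(W)+\theta N(\xi+\eta)(W)\le\epsilon'N .
\end{equation}
For $\theta<1$ this is the first case, applied to $(\eta+\theta\xi)/(1-\theta)$. For $\theta=1$ it holds because the Harder--Narasimhan filtration of $\xi+\eta$ is defined over $K$. For $W=V_N$ the left side is bounded.

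Let $\lambda_N$ be the Harder--Narasimhan filtration of $d_N$. Pair \eqref{eq:mixed} with it. Since $\langle d_N,\lambda_N\rangle\ge0$, we obtain for $N\gg0$
\begin{equation}\label{eq:drift}
\langle\xi+\eta,\lambda_N\rangle\le 3\epsilon'|\lambda_N|/\theta .
\end{equation}

By specialization, the Harder--Narasimhan polygon of $d_{N+s}$ lies below that of $d'=d_N+m+s\eta$, where $m$ is the change of degree caused by the sublattices at $t_1,\dots,t_s$. The function $m$ is bounded independently of $N$. The terms $W$ of $\lambda_N$ are defined over the perfect closure of $k(M_N)$. So Lemma \ref{lem:combs}(3) and the definition of the mean give $m(W)\le s\xi(W)$ for these $W$, with equality for $V_N$.

The polygon of $d'$ in turn lies below that of the sum of the graded pieces of $\lambda_N$, with the degree functions induced by $d'$. On each piece, the new slopes differ from the old common slope by bounded amounts, whose sum is the change of degree of the piece. Expanding the sum of their squares gives
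\[
|\lambda_{N+s}|^2\le|\lambda_N|^2+2s\langle\xi+\eta,\lambda_N\rangle+O(1).
\]
With \eqref{eq:drift}, this shows $\limsup|\lambda_N|/N\le3\epsilon'/\theta$. Since $\theta$ does not depend on $\epsilon'$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
The sheaf $\Omega_Y\otimes H^2$ is globally generated. So the generic fibre of $T_Y\otimes H^{-2}$ is a subspace $V\subset K_0^m$, and $V_N=T_{u_N}\otimes u_N^*H^{-2}$. Put $V'=\bigwedge^{n-1}V$. Then
\[
V'_N=T_{u_N}^\vee\otimes\det V_N\otimes u_N^*H^2 .
\]
Let $c=2H\cdot C-\hgt_C(V)$. By \eqref{eq:heights} and \eqref{eq:degree}, applied to $V$ and to the line spanned by $y$, the bundle $\det V_N\otimes u_N^*H^2$ has degree $N(qc+c')+O(1)$, with $c'$ independent of $q$.

We claim that $-\hgt_C(W)\le(c-1)\dim W$ for all $W\subset V'\otimes K$. Suppose that $W$ is defined over $K_0$; the general case is the same after a Frobenius pull-back. Its Pl\"ucker vector is a nonzero section over $Y^{\sm}$ of
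\[
\textstyle\OO(\sum\pi_i(W)B_i)\otimes\bigwedge^{\dim W}V'\otimes\OO_{J_lY^{\sm}} .
\]
It remains nonzero on a general deformation of $f$. There, by \eqref{eq:flag}, the last factor is filtered by line bundles of degree $\le0$, and $V'$ by line bundles of degree $\le c-1$. This proves the claim.

Take two large values $q_0<q$ as in Lemma \ref{lem:teeth}. By \eqref{eq:heights} and Lemma \ref{lem:lattice},
\[
\hgt_q=\hgt_{q_0}+(q-q_0)\hgt_C\ge(q-q_0)\hgt_C .
\]
Apply Lemma \ref{lem:slopes} to $V'$ with $\eta=0$ and $\epsilon=1$. For $N\gg0$, the summands of $V'_N$ have degree at most $N((q-q_0)(c-1)+1)$. So those of $T_{u_N}$ have degree at least $N(q-c'')-O(1)$, with $c''$ independent of $q$. Roots of type $i\ne0$ map to $Y^{\sm}$, so $\deg w_{u_N}\le N\delta+O(1)$. It remains to take $q>c''+3\delta$ and $N\gg0$.
\end{proof}

This completes the proof of Theorem \ref{thm:ample}, and we are left with Lemma \ref{lem:restriction}. Suppose that a bundle on a curve has a filtration by subbundles near a point $t$, with an adapted local basis $e_i$ of integer weights $a_i$. Its \emph{modification} at $t$ is the bundle generated near $t$ by the $(\tau-t)^{-a_i}e_i$. We begin with constant filtrations.

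\begin{lem}\label{lem:hecke}
Let $\varphi_1,\dots,\varphi_m$ be filtrations of a vector space $V$ over an algebraically closed field, with integer weights. Suppose that $V$ is semistable for the sum of their degree functions. Then for all sufficiently divisible $N$, modifying $V\otimes\OO_{\PP^1}$ by each $\varphi_i$ at $N$ general points gives a balanced bundle.
\end{lem}

\begin{proof}
It is enough to find one $N$ and one choice of distinct points, by openness and by pulling back under general polynomial maps. We use induction on $\dim V$, and then on $m$. Dimension one is trivial. If $V$ is strictly semistable, apply the induction hypothesis to a subspace and a quotient of the same slope.

Suppose that $V$ is stable and $\dim V\ge2$, so that $m\ge2$. Choose a basis adapted to both $\varphi_1$ and $\varphi_2$, and let $\psi$ be the filtration obtained by adding their weights. A modification by $\psi$ is a limit of modifications by $\varphi_1$ and $\varphi_2$ at two colliding points. So it suffices to prove the lemma for
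\[
(1-\theta)(\varphi_1+\varphi_2)+\theta\psi+\varphi_3+\dots+\varphi_m
\]
for one rational $\theta\in[0,1]$, after clearing denominators. If $V$ is stable for $\theta=1$, we use the induction on $m$. Otherwise it is strictly semistable for some rational $\theta$, and that case has been treated.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:restriction}]
We prove the following by induction on $\rk E$, for all $U$ and $u$. If $E$ is $u$-semistable, and finitely many other bundles are balanced on $u$, then all of them and $E$ are balanced on a free curve whose class is a multiple of that of $u$. Rank one is trivial. If $E$ is strictly semistable, apply the induction hypothesis to a subsheaf and a quotient of the same slope.

The Frobenius pull-back of $E$ is again semistable, by the argument of Mehta and Ramanathan \cite{MR}. If it were not, its Harder--Narasimhan factors would have smaller rank, so they would be balanced on some free curve of proportional class. The second fundamental form of the maximal destabilizing subsheaf for the canonical connection vanishes on the deformations of that curve, for degree reasons. So this subsheaf descends and destabilizes $E$, a contradiction. We may therefore replace $E$ by a Frobenius pull-back.

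Let $M$ be a smooth variety of general deformations of $u$, open in $\operatorname{Hom}(\PP^1,U)$, on which $E$ has constant splitting type and the other bundles are balanced. The evaluation $M\to U$ at $0$ is smooth. The splitting gives a filtration $\varphi$ of the pull-back of $E$ to $M$, weighted by the degrees of the summands. After a Frobenius pull-back and the removal of a subset of codimension two, its mean $\xi$ over $k(U)$ is a filtration of $E$ by subbundles, with rational weights $\xi_i$. We may still assume that $E$ is stable.

Over $\overline{k(U)}$, refine $\xi$ so that its graded pieces are stable for the averaged degree function. Choose the same large number of general points on each component of the fibre of $M$. By a dimension count, any subspace of a graded piece has non-generic degree at only boundedly many of these points. So the pieces are stable for the sum of the corresponding filtrations. Lemma \ref{lem:hecke} now gives an integer $N_1$ with the following property.
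\begin{equation}\label{eq:cluster}
\parbox{0.85\textwidth}{Over a general $x\in U$ there are $m_1,\dots,m_{N_1}\in M$ and distinct $c_1,\dots,c_{N_1}\in\Aff^1$ such that modifying $\gr^\xi_iE_x\otimes\OO$ by each $\varphi(m_\nu)$ at $c_\nu$ gives a balanced bundle of slope $b_i=N_1\xi_i$.}
\end{equation}
We may assume that the relative position of $\varphi$ and $\xi$ is constant on $M$.

Next we find a handle. This is a map $h:\PP^1\to U$ with $h^*T_U$ nef, on which the other bundles are balanced, such that modifying $h^*E$ by $N_1\xi$ at some points $t_j$ with $h(t_j)$ general gives a balanced bundle. If $\xi$ has one step, take a constant map and one point. Otherwise $E$ is strictly semistable for $(1-\theta)\deg_u+\theta\xi$, for some rational $\theta\in(0,1)$. Let $E'$ be the modification by $N_1\xi$ along $U\times\{0\}$ of the pull-back of $E$ to $U\times\PP^1$. Consider the free curve $\tau\mapsto(u(\tau^\alpha),\tau^\beta)$, where $\alpha:N_1\beta=(1-\theta):\theta$. The maximal destabilizing subsheaf of $E'$ for this curve is $\mathbb G_m$-invariant, so generically it comes from $U$. Hence $E'$ is strictly semistable. By the case already treated, $E'$ and the other bundles are balanced on a free curve $(h,\psi)$ of proportional class. Take it general, and let the $t_j$ be the zeros of $\psi$, which are then simple.

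We now express each modification by $N_1\xi$ as a limit of modifications by $\varphi$. Say $t_j=0$, and trivialize $h^*E$ near $0$ so that $\xi$ is constant. Lift $h$ \'etale locally to curves $m_\nu(\tau)$ in $M$ through the points of \eqref{eq:cluster}. For a parameter $\sigma\ne0$, modify by $\varphi(m_\nu(\tau))$ at $\tau=\sigma c_\nu$. In the coordinate $\tau'=\tau/\sigma$, these modifications of the trivial bundle form a family of bundles on $\PP^1$ which extends to $\sigma=0$. By \eqref{eq:cluster}, its graded pieces for $\xi$ are balanced with decreasing slopes $b_i$ near $\sigma=0$. So it splits, and on $\Aff^1$ it has a basis of sections
\[
v=\tau'^{-b_i}(e+O(1/\tau')),
\]
regular in $\sigma$, where $e$ runs through a basis adapted to $\xi$. As $\sigma\to0$, the sections $\sigma^{-b_i}v(\tau/\sigma)$ tend to $\tau^{-b_i}e$. So the limit is the modification by $N_1\xi$. For general $\sigma$ we thus have distinct points $p_\nu\in\PP^1$ and germs $m_\nu$ lifting $h$ at $p_\nu$, such that the modification $E''$ of $h^*E$ by the $\varphi(m_\nu)$ is balanced.

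Finally we realize $E''$ by smoothing a comb. Put $\tau_\nu=\tau-p_\nu$. We deform $h$ on $\PP^1\setminus\{p_\nu\}$, and the formal germs $m_\nu$, order by order in $\eps$. On the punctured formal neighbourhood of $p_\nu$, we require $h$ to equal the value of the curve $m_\nu$ at the point $\eps/\tau_\nu$. Since $M\to U$ is smooth, the obstruction at each step lies in $H^1(h^*T_U)=0$. These data glue and algebraize to a map to $U$ from the blow-up of $\PP^1_{k[[\eps]]}$ at the points $p_\nu$ of the closed fibre.

The closed fibre is now a comb with handle $h$ and teeth in $M$. So the generic fibre is free, its class is a multiple of that of $u$, and the other bundles are balanced on it. Near an exceptional curve $D$, the map factors through $\PP^1\times M$, where $E$ splits locally over $M$. So the pull-back of $E$ is $\bigoplus\OO(-a_iD)$ there, with $a_i$ the weights of $\varphi$. Hence the reflexive hull of its direct image on $\PP^1_{k[[\eps]]}$ has closed fibre $E''$. It follows that $E$ is balanced on the generic fibre.
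\end{proof}

We end with what we have not been able to prove. If $X$ has Picard number one and a free curve, then $\mu_{\min}(T_X)\ge0$. So for smooth Fano varieties of Picard number one, Theorem \ref{thm:main} decides separable rational connectedness completely, and it decides separable uniruledness except in the following case.

\begin{ques}
Let $X$ be a smooth Fano variety of Picard number one which is not $F$-split and has $\mu_{\min}(T_X)=0$. Is $X$ separably uniruled?
\end{ques}

\begin{rem}
The main use of the $F$-splitting is to obtain the cover $Y\to X$ in (B). Without it we do not know that some purely inseparable cover has ample tangent bundle on a curve. Nor do we know that such a cover is of Fano type, which is what bounds $r'$ in Lemma \ref{lem:teeth}.
\end{rem}

\begin{ex}
Some condition on the singularities is needed in Theorem \ref{thm:main}(2). The projective cone over an ordinary plane cubic is an $F$-split surface of Picard number one with $-K_X$ ample, and $T_X$ is nef on a general plane section. Its smooth locus is a line bundle over the cubic, so it contains no complete rational curve.
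\end{ex}

\end{document}
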